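\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\svec}{\boldsymbol{s}}
\newcommand{\tvec}{\boldsymbol{t}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\logit}{logit}

\title{Bipartite graphs and directed graphs of any density\\
with specified degrees and forbidden edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

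\begin{document}
\maketitle

\begin{abstract}
Consider the simple bipartite graphs with $M$ edges that have degrees $\svec$
on one side, degrees $\tvec$ on the other, and no edge in common with a given
graph~$H$. We find their asymptotic number when the largest degree is $o(M)$
and the maximum entropy matrix satisfies a flatness condition and an expansion
condition. One formula serves from bounded degrees up to positive density. The
ratio between two degrees, and between the sizes of the two sides, may be
arbitrarily large, and $H$ may have positive density. As applications, we
count semiregular bipartite graphs in all the ranges that remained open, and
prove a conjecture of Hasheminezhad and McKay on factorisations of $K_{m,n}$
for every fixed number of factors. Corresponding results hold for digraphs.
The proof is an entropy interpolation, controlled by an inequality for stable
polynomials.
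\end{abstract}

\section{Introduction}\label{s:intro}

Fix positive integer vectors $\svec=(s_1,\ldots,s_m)$ and
$\tvec=(t_1,\ldots,t_n)$ with common sum~$M$. Our bipartite graphs have $m$
labelled vertices on one side, called \emph{rows}, and $n$ on the other,
called \emph{columns}. Given such a graph $H$, write $\B(\svec,\tvec,H)$ for
the set of simple bipartite graphs with row degrees $\svec$ and column degrees
$\tvec$ that use no edge of~$H$. These are the 0-1 matrices with given line
sums and a given set of compulsory zeros.

We determine $\abs{\B(\svec,\tvec,H)}$ to within a factor $1+o(1)$; see
Theorem~\ref{main}. For example, there is an absolute constant $c>0$ such that
the theorem applies whenever $s_{\max}t_{\max}\le cM$, every degree is $o(M)$,
and the prescribed degrees of the $H$-neighbours of each vertex add up to at
most~$cM$. It also applies to nearly semiregular degrees of any density,
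however fast or slowly $m$ grows with~$n$.

\medskip

The earlier precise results fall into three groups. For sparse graphs and
empty $H$, Greenhill, McKay and Wang~\cite{GMW} reached
$s_{\max}t_{\max}=o(M^{2/3})$. Forbidden edges were treated by
McKay~\cite{Silver}, and recently by Greenhill, Hasheminezhad, Iliffe and
McKay~\cite{GHIM}, who find the probability of avoiding $H$ under conditions
that include $s_{\max}t_{\max}=o(M)$ and $\sum_{jk\in H}s_jt_k=o(M^{5/3})$.

For dense graphs, Greenhill and McKay~\cite{GM}, extending \cite{CM,CGM},
obtained a formula when $m$ and $n$ agree to within a factor $n^{\eps}$, the
density stays $\Omega(1/\log n)$ away from $0$ and~$1$, the degrees are within
$O(n^{1/2+\eps})$ of their averages, and $H$ has $O(n^{1+2\eps})$ edges and
degrees $O(n^{1/2+\eps})$. That theorem is our point of departure. Barvinok
and Hartigan~\cite{BH} allowed much more variation in the degrees, for empty
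$H$, provided $m=\Theta(n)$ and the entries of the maximum entropy matrix are
bounded away from $0$ and~$1$. Isaev, Iyer and McKay~\cite{IIM} allowed the
complement of $H$ to be an expander with degrees as low as $n^{1/3+\eps}$,
again with those entries bounded away from $0$ and~$1$.

Between the sparse and dense ranges, Liebenau and Wormald~\cite{LW} handled
nearly semiregular degrees when $m$ and $n$ are not too far apart and $H$ is
empty or a perfect matching. Isaev and McKay~\cite{IM} count irregular factors
of dense graphs to any precision when the average degree is a power of~$n$,
but their host graph must be far from bipartite. Gaps remained even for
semiregular degrees and empty $H$: the case of density $\frac12$ with
$m=n^{2/3}$ is one of those listed in~\cite{HM}.

When all degrees are~$1$ the problem is to estimate a permanent. Here
McCullagh~\cite{McC} found a determinantal formula (see also \cite{DW,Li}),
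and the spectral factor in our theorem generalises his. Our leading factor is
the Bethe approximation, studied for permanents by Vontobel~\cite{Vontobel}.
Stable polynomials were used to obtain lower bounds for this kind of problem
by Gurvits~\cite{Gurvits} and by Straszak and Vishnoi~\cite{SV}. That the
correction to the Bethe approximation should come from cycles is suggested by
the loop series of Chertkov and Chernyak~\cite{CC}.

Theorem~\ref{main} covers the ranges quoted above from
\cite{GMW,GHIM,GM,BH,LW}. In the range of \cite{GM} its error term is also at
least as good. Elsewhere the gain is in range rather than precision, since the
error terms of \cite{GMW,LW,McC} can be smaller than ours. We do not cover the
sparse host graphs of~\cite{IIM}.

\medskip

Section~\ref{s:graphs} contains the results on bipartite graphs and
Section~\ref{s:digraphs} those on digraphs. The enumeration theorem on which
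they rest is proved in Section~\ref{s:proof}. Unless we say otherwise,
constants implicit in $O(\,)$ depend only on the parameter $\gamma$ introduced
below. We write $\logit x=\log(x/(1-x))$, applied to vectors entry by entry.

\section{Factors of bipartite graphs}\label{s:graphs}

Let $V$ be the set of all vertices, let $d_v$ be the prescribed degree of
$v\in V$, and let $E$ be the set of row--column pairs not in~$H$. Define
\[
 \Delta=\max_v d_v,\qquad \delta=\Delta/M,\qquad
 \xi=\bigl(\delta^{1/2}+\min\{\delta^{1/4},\Delta^{-1/2}\}\bigr)\log(1/\delta).
\]
The members of $\B(\svec,\tvec,H)$ are the vertices of the polytope
\[
 \PP=\Bigl\{q\in[0,1]^E : \sum_{e\ni v}q_e=d_v\text{ for all }v\in V\Bigr\}.
\]
A \emph{potential} is a vector of the form $(\phi_u+\phi_v)_{uv\in E}$.
For any vector $q$ with entries in $[0,1]$, put
$h(q)=-\sum_e\bigl(q_e\log q_e+(1-q_e)\log(1-q_e)\bigr)$.
If $\PP$ meets $(0,1)^E$, then $h$ is maximised on $\PP$ at the unique
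$\lambda\in\PP\cap(0,1)^E$ for which $\logit\lambda$ is a potential. This is
Barvinok's \emph{maximum entropy matrix}~\cite{Barvinok}.

For $0<\gamma<1$, call $q\in(0,1)^E$ \emph{$\gamma$-admissible} if
\begin{itemize}
\item[(A1)] $q_e\le 1-\gamma$ and $q_{uv}\le d_ud_v/(\gamma M)$ for every
 edge $e=uv$;
\item[(A2)] $\sum_{e=uv}q_e(f_u-f_v)^2\ge
 \gamma\min_{a\in\mathbb R}\sum_v d_v(f_v-a)^2$ for every $f\in\mathbb R^V$.
\end{itemize}
For $q\in\PP$, condition (A2) says that the second singular value of the
$m\times n$ matrix $(q_{uv}/\sqrt{d_ud_v})$ is at most $1-\gamma$. Entries
outside $E$ are taken to be zero.

For $q\in\PP$, let $S_v(q)$ be the greatest entropy of a random $d_v$-subset
of the edges at $v$ that contains each such edge $e$ with probability~$q_e$.
The \emph{Bethe entropy} and its maximum are
\[
 \Phi(q)=\sum_{v\in V}S_v(q)-h(q),\qquad \Phi^*=\max_{q\in\PP}\Phi(q).
\]
We will see that $\Phi$ is concave. Finally, put
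\[
 w_e=\lambda_e(1-\lambda_e),\qquad \sigma_v=\sum_{e\ni v}w_e,\qquad
 W=\sum_{e\in E}w_e,
\]
and let $1=\theta_1\ge\theta_2\ge\cdots$ be the singular values of the
$m\times n$ matrix $\Gamma=(w_{uv}/\sqrt{\sigma_u\sigma_v})$.

\begin{thm}\label{main}
For each $\gamma\in(0,1)$ there is $\delta_0>0$ with the following property.
If $\lambda$ exists and is $\gamma$-admissible, and $\delta\le\delta_0$, then
\[
 \abs{\B(\svec,\tvec,H)}=\sqrt{2\pi W}\,
 \exp\bigl(\Phi^*-\tfrac12+O(\xi)\bigr)
 \prod_{i\ge2}\frac{e^{-\theta_i^2/2}}{\sqrt{1-\theta_i^2}}.
\]
\end{thm}

The product lies between $1$ and a constant depending on~$\gamma$. When
$\Delta=o(M^{2/3})$, the quantity $\Phi^*$ can be written in terms of
$\lambda$ alone. Let $P_v$ be the probability that $v$ gets degree $d_v$ when
the edges $e\in E$ are chosen independently with probabilities~$\lambda_e$.
For $e\ni v$ define
\[
 z_{e,v}=\frac1{\sigma_v}\Bigl(\lambda_e-\frac1{\sigma_v}
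   \sum_{f\ni v}w_f\lambda_f\Bigr).
\]

\begin{thm}\label{explicit}
Under the conditions of Theorem~\ref{main}, the following hold.
\begin{itemize}
\item[(a)] $\Phi^*=h(\lambda)+\sum_v\log P_v+Q+O(\Delta^3/M^2)$, where
\[
 Q=\tfrac12\min_{\phi\in\mathbb R^V}\sum_{e=uv}w_e(z_{e,u}+z_{e,v}+\phi_u+\phi_v)^2
   -\tfrac12\sum_{e=uv}w_e(z_{e,u}^2+z_{e,v}^2)=O(\Delta^2/M).
\]
\item[(b)] A uniformly random graph in $\B(\svec,\tvec,H)$ contains $e\in E$
with probability $\lambda_e\bigl(1+O(\delta\log^2(1/\delta))\bigr)$.
\end{itemize}
\end{thm}

Both theorems are proved in Section~\ref{s:proof}. The hypothesis on $\lambda$
can often be checked from the degrees.

\begin{lemma}\label{sufficient}
There are absolute constants $c,\gamma>0$ such that $\lambda$ exists and is
$\gamma$-admissible whenever $\sum_{v:\,uv\in H}d_v\le cM$ for every $u\in V$
and one of the following holds:
\begin{itemize}
\item[(i)] $s_{\max}t_{\max}\le cM$;
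\item[(ii)] $M\le\frac23mn$, and $\abs{ms_j/M-1}\le c$ and
 $\abs{nt_k/M-1}\le c$ for all $j,k$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $p_{uv}=d_ud_v/M$. The sum of $p_{uv}(f_u-f_v)^2$ over all row--column
pairs is at least $\min_a\sum_vd_v(f_v-a)^2$, and the pairs in $H$ contribute
at most $2c$ times this minimum. So, for small $c$, the restriction of $p$ to
$E$ is $\frac14$-admissible. Its sum at $v$ is $d_v(1+O(c))$, and in both
cases $\logit p$ differs from a potential by $O(c)$ in each entry. Now apply
Lemma~\ref{perturb}(b) below.
\end{proof}

The hypotheses of \cite[Theorem~2.1]{GM} imply those of case~(ii), after
taking complements within $E$ if the density exceeds~$\frac12$. They also give
$\xi+\Delta^3/M^2=O(n^{-1/2+\eps})$. Thus Theorems \ref{main}
and~\ref{explicit}(a) apply throughout the range of that theorem, with an
error no larger than its $O(n^{-b})$, $b<\frac12$.

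The semiregular case needs no optimisation and no restriction on~$\Delta$.
We say that a bipartite graph is \emph{semiregular of density $\rho$} if its
rows have degree $\rho n$ and its columns have degree~$\rho m$.

\begin{cor}\label{semiregular}
Let $m\le n$ with $m\to\infty$. Let $E$ be semiregular of density
$\rho\ge\gamma$, let $\theta_1\ge\theta_2\ge\cdots$ be the singular values of
its biadjacency matrix divided by $\rho\sqrt{mn}$, and suppose that
$\theta_2\le1-\gamma$. If $0<\alpha<\rho$ and $\alpha m,\alpha n$ are
integers, then the number of spanning semiregular subgraphs of $E$ of density
$\alpha$ is
\[
 \binom{\rho mn}{\alpha mn}^{\!-1}\binom{\rho n}{\alpha n}^{\!m}
 \binom{\rho m}{\alpha m}^{\!n}
 \exp\bigl(-\tfrac12+O(m^{-1/4}\log m)\bigr)
 \prod_{i\ge2}\frac{e^{-\theta_i^2/2}}{\sqrt{1-\theta_i^2}}.
\]
\end{cor}

\begin{proof}
By complementation within $E$, assume $\alpha\le\rho/2$. Then
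$\lambda_e=\alpha/\rho$ for all $e$, this vector is
$\min\{\gamma,\frac12\}$-admissible, and $\delta=1/m$. Each $S_v$ is a
symmetric function, so $\lambda$ is a stationary point of $\Phi$ on $\PP$ and
hence, by concavity, a maximum. Therefore
$e^{\Phi^*}=\binom{\rho n}{\alpha n}^m\binom{\rho m}{\alpha m}^ne^{-h(\lambda)}$.
Stirling's formula gives
$\binom{\rho mn}{\alpha mn}=(2\pi W)^{-1/2}e^{h(\lambda)+O(1/M)}$.
\end{proof}

Since $\theta_2\le(1-\rho)/\rho$, the spectral condition holds for every
semiregular $H$ of density at most $\frac12-\gamma$. Dividing by the case
$\rho=1$ gives the probability that a random semiregular graph avoids such
an~$H$.

Now let $\boldsymbol\alpha=(\alpha_0,\ldots,\alpha_k)$ be positive numbers
with sum~$1$, possibly depending on $m$ and $n$, such that all $\alpha_im$ and
$\alpha_in$ are integers. Let $R(\boldsymbol\alpha)$ count the ordered
partitions of the edges of $K_{m,n}$ into semiregular graphs of these
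densities, and put
\[
 R_0(\boldsymbol\alpha)=\binom{mn}{\alpha_0mn,\ldots,\alpha_kmn}^{\!-1}
 \binom{n}{\alpha_0n,\ldots,\alpha_kn}^{\!m}
 \binom{m}{\alpha_0m,\ldots,\alpha_km}^{\!n}.
\]
Hasheminezhad and McKay \cite[Conjecture~1.2]{HM} conjectured the following
formula for $k=o(m)$. The case $k=1$ was conjectured, in a stronger form, by
Canfield and McKay~\cite{CM}.

\begin{thm}\label{factorisations}
Fix $k\ge1$. If $n\to\infty$ with $2\le m\le n$, then
$R(\boldsymbol\alpha)\sim R_0(\boldsymbol\alpha)\,(1-1/m)^{k(m-1)/2}$.
\end{thm}

\begin{proof}
For bounded $m$ this is \cite[Theorem~1.3(f)]{HM}. By passing to subsequences
we may therefore assume that $m\to\infty$. We prove
$R(\boldsymbol\alpha)\sim e^{-k/2}R_0(\boldsymbol\alpha)$ by induction from
the trivial case $k=0$, allowing constants to depend on~$k$.

Assume that $\alpha_0$ is the largest density, and put
$\rho=\alpha_0+\alpha_k\ge1/(k+1)$ and
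$\boldsymbol\alpha'=(\rho,\alpha_1,\ldots,\alpha_{k-1})$. Merging classes $0$
and $k$ turns a partition of type $\boldsymbol\alpha$ into one of
type~$\boldsymbol\alpha'$. Fix $\eps\in(0,\frac12)$, and call a partition of
either type \emph{bad} if the merged class has $\theta_2>\eps$.

Colour the edges of $K_{m,n}$ independently with
probabilities~$\boldsymbol\alpha$. Each partition of type $\boldsymbol\alpha$
has probability
$\prod_i\alpha_i^{\alpha_imn}=e^{o(mn)}/R_0(\boldsymbol\alpha)$. If it is bad,
the biadjacency matrix $A$ of the merged class satisfies
$\norm{A-\rho J}>\eps\rho\sqrt{mn}$, where $J$ is the all-ones matrix. By
Hoeffding's inequality on $\frac14$-nets of the two unit spheres, this event
has probability at most $2\cdot9^{m+n}e^{-\eps^2\rho^2mn/2}$. So there are
$o(R_0(\boldsymbol\alpha))$ bad partitions of type $\boldsymbol\alpha$, and
likewise $o(R_0(\boldsymbol\alpha'))$ of type~$\boldsymbol\alpha'$.

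Every other partition of type $\boldsymbol\alpha'$ has
$\sum_{i\ge2}\theta_i^4\le\eps^2\sum_i\theta_i^2=\eps^2/\rho$. By
Corollary~\ref{semiregular}, it arises from
$e^{-1/2+O(\eps^2)+o(1)}R_0(\boldsymbol\alpha)/R_0(\boldsymbol\alpha')$
partitions of type~$\boldsymbol\alpha$. Apply the induction hypothesis and let
$\eps\to0$.
\end{proof}

\section{Factors of digraphs}\label{s:digraphs}

Now let $H$ be a simple loopless digraph on $\{1,\ldots,n\}$, and let
$\D(\svec,\tvec,H)$ consist of the simple loopless digraphs with out-degrees
$\svec$ and in-degrees $\tvec$ that share no arc with~$H$. Let $\widetilde H$
be the bipartite graph joining row $j$ to column $k$ when $j=k$ or $jk$ is an
arc of~$H$. The quantities of Section~\ref{s:graphs} now refer to
$(\svec,\tvec,\widetilde H)$.

\begin{thm}\label{digraphs}
Let $c$ be as in Lemma~\ref{sufficient}, and suppose that condition (i) or
(ii) of that lemma holds. Suppose also that $\delta\to0$, and that all the
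sums $\sum_{k:\,jk\in H}t_k$ and $\sum_{j:\,jk\in H}s_j$ are at most $cM/2$.
Then $\abs{\D(\svec,\tvec,H)}$ is given by the formula of Theorem~\ref{main},
and both conclusions of Theorem~\ref{explicit} hold.
\end{thm}

\begin{proof}
Adjacency matrices identify $\D(\svec,\tvec,H)$ with
$\B(\svec,\tvec,\widetilde H)$. The diagonal adds at most $\delta M$ to each
of the sums in Lemma~\ref{sufficient}, so that lemma applies.
\end{proof}

\begin{cor}
Let $H$ be $x$-regular with $x\le n/3$, put $r=n-1-x$, and let $1\le d<r$.
Let $\theta_1\ge\theta_2\ge\cdots$ be the singular values of $(J-I-A_H)/r$,
where $A_H$ is the adjacency matrix of~$H$. As $n\to\infty$, a uniformly
random $d$-regular loopless digraph avoids $H$ with probability
\[
 \frac{\binom rd^{2n}\binom{n(n-1)}{dn}}{\binom{n-1}d^{2n}\binom{rn}{dn}}\,
 \exp\bigl(O(n^{-1/4}\log n)\bigr)
 \prod_{i\ge2}\frac{e^{-\theta_i^2/2}}{\sqrt{1-\theta_i^2}}.
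\]
\end{cor}

\begin{proof}
Apply Corollary~\ref{semiregular} to $J-I-A_H$, for which
$\theta_2\le(x+1)/r$, and to $J-I$, for which the product is $1+O(n^{-3})$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{explicit}}\label{s:proof}

In this section $E$ may have parallel edges. Then $q_{uv}$ and $w_{uv}$ denote
sums over the edges joining $u$ and $v$, also in (A1) and in~$\Gamma$. We
assume throughout that $\delta$ is small enough in terms of $\gamma$, and we
shorten ``$\gamma$-admissible'' to ``admissible''. Multiplying the entries of
an admissible vector by factors in $[1-\gamma/2,1+\gamma/2]$ leaves it
$\gamma/2$-admissible, so our lemmas apply to such perturbations too. Put
$\eps_v=1$ for rows, $\eps_v=-1$ for columns, and
$\delta'=\delta\log^2(1/\delta)$.

The quantities $w_e,\sigma_v,W,\Gamma,\theta_i$ will be formed from whichever
vector is under discussion, in place of~$\lambda$. For admissible $q\in\PP$ we
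have $\gamma q_e\le w_e\le q_e$, and so
\begin{gather}
 \gamma d_v\le\sigma_v\le d_v,\qquad
 q_{uv}=O(\delta\min\{d_u,d_v\}),\qquad w_{uv}=O(\sigma_u\sigma_v/M),
 \label{flat}\\
 \sum_{e=uv}w_e(f_u-f_v)^2\ge\gamma^2\min_a\sum_v\sigma_v(f_v-a)^2.\label{gap}
\end{gather}
In particular $\theta_2\le1-\gamma^2$, and $\Gamma$ has Frobenius norm $O(1)$.
Define
\[
 \Lambda(q)=\tfrac12\log(2\pi W)-\tfrac12\sum_{i\ge2}\log(1-\theta_i^2)
 -\tfrac12\sum_{e=uv}\frac{w_e^2}{\sigma_u\sigma_v}.
\]
Without parallel edges the last sum is $1+\sum_{i\ge2}\theta_i^2$, so
Theorem~\ref{main} asserts that
$\log\abs{\B(\svec,\tvec,H)}=\Phi^*+\Lambda(\lambda)+O(\xi)$.
Let $S(q)$ be the greatest entropy of a random integer point of $\PP$ with
mean~$q$. We will deduce Theorem~\ref{main} from the following.

\begin{thm}\label{entropy}
If $q\in\PP$ is admissible, then $S(q)=\Phi(q)+\Lambda(q)+O(\xi)$.
\end{thm}

\begin{proof}[Outline of proof]
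Subsections \ref{s:perturb}--\ref{s:switch} give first-order information about
$\Phi$ and~$S$. In Subsection~\ref{s:cut} we cut each edge into two halves and
couple them with a strength $\tau\in[0,1)$, keeping all means fixed. The
difference $S-\Phi$ becomes an integral over $\tau$ of certain correlations.
In Subsection~\ref{s:green} we show that these correlations nearly solve a
Laplace equation, and integrating its Green function produces~$\Lambda$. This
works when $\Delta$ is large. Subsection~\ref{s:merge} reduces the other case
to that one, and Subsection~\ref{s:finish} passes from entropy to counting.
\end{proof}

We use these standard facts about exponential families \cite[Chapter~3]{WJ}.
Let $\Omega$ be a finite set of vectors, $b$ a real function on $\Omega$, and
$q$ a point in the relative interior of the convex hull of~$\Omega$. Over the
distributions $\nu$ on $\Omega$ with mean $q$,
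\begin{equation}\label{dual}
 \max_\nu\,(\Ent\nu+\E_\nu b)=\min_y\,\log\sum_{x\in\Omega}e^{b(x)+y\cdot(x-q)}.
\end{equation}
The maximiser is the unique distribution with mean $q$ that is proportional to
$e^{b(x)+y\cdot x}$ for some~$y$. The vector $y$ is unique up to vectors whose
scalar product is constant on $\Omega$, and can be chosen smoothly in $(b,q)$.
The value \eqref{dual} has gradient $-y$ in $q$ and gradient $\nu$ in~$b$.
The left side is continuous in $q$ on the whole convex hull.

\subsection{Perturbing the edge probabilities}\label{s:perturb}

\begin{lemma}\label{perturb}
Let $p$ be admissible, with $\abs{\sum_{e\ni v}p_e-d_v}\le\eta d_v$ for all
$v$, where $\eta$ is small enough in terms of~$\gamma$.
\begin{itemize}
\item[(a)] If $\sum_v\eps_v\rho_v=0$, the equations
 $\sum_vw_{uv}(\phi_u+\phi_v)=\rho_u$ $(u\in V)$ have a solution, linear in
 $\rho$, with $\norm\phi_\infty=O(\max_v\abs{\rho_v}/\sigma_v)$.
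\item[(b)] For each $\zeta\in[-\eta,\eta]^E$ there is a unique
 $q\in\PP\cap(0,1)^E$ such that $\logit q-\logit p-\zeta$ is a potential. It
 is continuous in $\zeta$, and $q_e=p_e(1+O(\eta))$.
\end{itemize}
\end{lemma}

\begin{proof}
The bounds \eqref{flat} and \eqref{gap} hold for $p$ up to constant factors.
For (a), assume $\abs{\rho_v}\le\sigma_v$ and put $f_v=\eps_v\phi_v$. The
equations become $\sigma_uf_u-\sum_vw_{uv}f_v=\eps_u\rho_u$. By \eqref{gap}
there is a unique solution with $\sum\sigma_vf_v=0$, and it satisfies
$\sum\sigma_vf_v^2=O(\sum\sigma_v\abs{f_v})$. Hence
$\sum\sigma_v\abs{f_v}=O(M)$ by Cauchy--Schwarz. The equation at $u$ and
\eqref{flat} now give $f_u=O(1)$.

In (b), any such $q$ maximises the strictly concave function
$h(q)+q\cdot(\logit p+\zeta)$ on $\PP$, which gives uniqueness and continuity.
For $\norm\phi_\infty\le1$ define $q(\phi)$ by
$\logit q_e(\phi)=\logit p_e+\zeta_e+\phi_u+\phi_v$, and put
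\[
 \rho_u(\phi)=d_u-\sum_{e\ni u}q_e(\phi)+\sum_vw_{uv}(\phi_u+\phi_v)
 =O\bigl(\sigma_u(\eta+\norm\phi_\infty^2)\bigr).
\]
Then $\sum\eps_u\rho_u(\phi)=0$. The map taking $\phi$ to the solution in (a)
for $\rho(\phi)$ sends the ball $\norm\phi_\infty\le C\eta$ into itself, for a
suitable constant~$C$. Brouwer's theorem gives a fixed point, and there
$q(\phi)\in\PP$.
\end{proof}

By Lidskii's inequality, a change in $\Gamma^{\mathsf T}\Gamma$ moves the
sequence $(\theta_i^2)$ in $\ell^1$ by at most the trace norm of the change.
If $q,q'\in\PP$ are admissible and $q'_e=q_e(1+O(\eta))$ for all $e$, then
their matrices $\Gamma$ differ by $O(\eta)$ in Frobenius norm. Hence
\begin{equation}\label{Lambdacont}
 \Lambda(q')=\Lambda(q)+O(\eta).
\end{equation}

\subsection{Estimating the entropy at one vertex}\label{s:vertex}

In this subsection $q$ is a vector with positive entries and integer sum~$d$.
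Let $\pi_q$ be the law of independent 0-1 variables with means $q_e$, let
$P(q)$ be the probability that their sum is $d$, and let $\mu_q$ be $\pi_q$
conditioned on this event. Let $S_0(q)$ be the greatest entropy of a random
$d$-subset with inclusion probabilities $q$. Put
\[
 I(q)=h(q)-S_0(q),\qquad \sigma=\sum_ew_e,\qquad
 z_e(q)=\frac1\sigma\Bigl(q_e-\frac1\sigma\sum_fw_fq_f\Bigr),
\]
and $\iota(d)=\log(d!\,e^d/d^d)$. We write $I_v$ for $I$ applied to the edges
at~$v$, so that $\Phi=h-\sum_vI_v$.

\begin{lemma}\label{vertex}
Suppose that $q_e\le\min\{1-\gamma,\,\delta d/\gamma\}$ for all~$e$.
\begin{itemize}
\item[(a)] In directions with sum zero, $I$ has gradient $-\zeta(q)$, where
 $\zeta$ is continuous and $\zeta_e(q)=z_e(q)+O(\delta^2)=O(\delta)$.
\item[(b)] $I(q)=-\log P(q)+\frac12\sum_ew_ez_e(q)^2+O(d\delta^3)$.
\item[(c)] $I(q)=\frac12\log(2\pi\sigma)+O(\delta+1/d)$.
\item[(d)] $I(q)=\iota(d)+O(\delta d)$.
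\end{itemize}
\end{lemma}

\begin{proof}
Let $X$ be any sum of independent 0-1 variables, with variance~$\sigma$. Put
$P_k=\Prob(X=k)$ and $\nabla P_k=P_{k-1}-P_k$. For $\abs{k-\E X}\le3$,
\begin{equation}\label{llt}
 P_k=(2\pi\sigma)^{-1/2}+O(\sigma^{-3/2}),\qquad \nabla^3P_k=O(\sigma^{-5/2}).
\end{equation}
Indeed, $\E e^{it(X-k)}$ has modulus at most $e^{-\sigma(1-\cos t)}$. For
$\abs t\le1$ its modulus is $e^{-\sigma t^2/2}+O(\sigma t^4e^{-\sigma t^2/3})$
and its argument is $\psi=O(\abs t+\sigma\abs t^3)$. Take real parts in the
inversion formula, using $\cos\psi=1+O(\psi^2)$ and
$\operatorname{Re}((e^{it}-1)^3e^{i\psi})=O(t^4+\abs{t^3\psi})$.

Now let the variables have means $p$, where $p$ satisfies the hypothesis of
the lemma with $\gamma/2$ in place of~$\gamma$. An integer mean is a
mode~\cite{Darroch}, so $P_d=\Omega(\sigma^{-1/2})$ by Chebyshev's inequality.
Let $P^e_k$ refer to the sum with variable $e$ omitted. Then
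$P=P^e+p_e\nabla P^e$, and \eqref{llt} gives
\begin{align*}
 \nabla P^e_d&=\nabla P_d-p_e\nabla^2P^e_d=\nabla P_d+O(\delta P_d),\\
 \nabla^2P^e_d&=\nabla^2P_d-p_e\nabla^3P^e_d=\nabla^2P_d+O(\delta P_d/\sigma).
\end{align*}
From $\sum_ep_eP^e_{k-1}=kP_k$ we get $\sum_ew_e\nabla P^e_k=(k-d)P_k$, so
\[
 \sum_ew_e\nabla P^e_d=0,\qquad \sum_ew_e\nabla^2P^e_d=-P_{d-1}.
\]
The first identity gives $\nabla P_d=O(\delta P_d)$, and then the second gives
$\nabla^2P^e_d=-(1+O(\delta))P_d/\sigma$. Thus
$\nabla P^e_d/P_d=\nabla P_d/P_d+p_e/\sigma+O(\delta^2)$, which equals
$z_e(p)+O(\delta^2)$ by the first identity again. So the mean $\bar x(p)$ of
$\mu_p$ satisfies
\begin{equation}\label{hajek}
 \bar x_e(p)=p_eP^e_{d-1}/P_d=p_e+w_e\nabla P^e_d/P_d
 =p_e+w_e\bigl(z_e(p)+O(\delta^2)\bigr).
\end{equation}
This is a uniform version of a formula of H\'ajek~\cite{Hajek}.

For a suitable constant $C$, the map $p\mapsto q+p-\bar x(p)$ therefore
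preserves the set of $p$ with sum $d$ and $\abs{p_e-q_e}\le C\delta q_e$. At a
fixed point $\bar x(p)=q$, so $\mu_p$ attains $S_0(q)$. By \eqref{dual}, $p$
is determined continuously by $q$, and $\nabla I=\logit p-\logit q$. Now (a)
follows from~\eqref{hajek}.

In terms of relative entropy,
$I(q)=\KL(\mu_p\Vert\pi_q)=-\log P(q)+\KL(\mu_p\Vert\mu_q)$.
With $p^t=p+t(q-p)$, equation \eqref{hajek} gives
\[
 \frac d{dt}\KL(\mu_p\Vert\mu_{p^t})
 =\sum_e\frac{q_e-p_e}{p^t_e(1-p^t_e)}\,(\bar x_e(p^t)-q_e)
 =t\sum_ew_ez_e(q)^2+O(d\delta^3),
\]
which proves (b). Also
$-\log P(q)\le I(q)\le\KL(\mu_p\Vert\pi_p)=-\log P(p)$, so (c) follows
from~\eqref{llt} and the lower bound on~$P_d$. For (d), use (a) along the
segment from $q$ to a vector supported on $N$ new coordinates, each equal to
$d/N$. The value of $I$ there tends to $\iota(d)$ as $N\to\infty$.
\end{proof}

The next lemma is due to Vontobel~\cite{Vontobel} when all degrees are~$1$.

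\begin{lemma}\label{concave}
The function $\Phi$ is concave on~$\PP$.
\end{lemma}

\begin{proof}
It suffices to show that $S_0-\frac12h$ is concave on vectors with entries in
$(0,1)$ and sum~$d$. The covariance matrix $C$ of the distribution attaining
$S_0(q)$ has diagonal $(w_e)$ and zero row sums. Its other entries are
nonpositive, by Newton's inequalities. Hence
$f^{\mathsf T}Cf\le2\sum w_ef_e^2$. By \eqref{dual}, the second derivative of
$-S_0$ in a direction $y$ with sum zero is
$\sup_f(2y\cdot f-f^{\mathsf T}Cf)\ge\frac12\sum y_e^2/w_e$. The right side is
the second derivative of~$-\frac12h$.
\end{proof}

\subsection{Switching along alternating cycles}\label{s:switch}

Long alternating cycles were used to compare edge probabilities
in~\cite{KRRS}. Here we choose the cycle by a random walk whose stationary
distribution does not depend on the current graph.

\begin{lemma}\label{switching}
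Let $p\in\PP$ be admissible, and let $\mu$ be the distribution on the integer
points of $\PP$ proportional to $\prod_ep_e^{x_e}(1-p_e)^{1-x_e}$. Then
$\E_\mu x_e=p_e(1+O(\delta'))$ for every~$e$.
\end{lemma}

\begin{proof}
Given $x$, direct each edge $f$ from its row to its column if $x_f=0$, and the
other way if $x_f=1$. Give it weight $\abs{x_f-p_f}\ge\gamma p_f$. At each
vertex $y$, the total weights entering and leaving both equal
$\sum_{f\ni y}x_f(1-p_f)\in[\gamma d_y,d_y]$. Let $K$ be the Markov chain that
leaves $y$ along an outgoing edge $f$ with probability $\abs{x_f-p_f}/(2d_y)$
and otherwise stays at~$y$. Its holding probabilities lie in
$[\frac12,1-\frac\gamma2]$ and its stationary distribution is
$\pi_y=d_y/(2M)$. Let $\Pi$ be the matrix with every row equal to~$\pi$.
Since $2K-I$ is a contraction of $L^2(\pi)$, we have
$\norm{K\psi}^2\le\av{\psi,K\psi}$ for all~$\psi$. Together with (A2), this
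shows that $K-\Pi$ has norm $1-\Omega(1)$ on $L^2(\pi)$.

Write $K=A+N$, where $A$ consists of the moves from rows to columns. By (A1),
$A(y,y')\le\pi_{y'}/\gamma$. Conditioning on the first such move gives
\begin{equation}\label{smooth}
 0\le(K^j-N^j)(y,y')\le\pi_{y'}/\gamma\qquad(j\ge0).
\end{equation}
A walk that uses only $N$ moves at most once, so $N^j$ has norm
$O(e^{-\Omega(j)})$ on both $L^1(\pi)$ and $L^\infty$. Put $A_0=A-\Pi$ and
expand $K^\ell-\Pi=(N+A_0)^\ell$ according to the first and last
factors~$A_0$. Apart from $N^\ell$, there are $O(\ell^2)$ terms of the forms
$N^iA_0N^j$ and $N^iA_0(K-\Pi)^kA_0N^j$. Each has norm $O(e^{-\Omega(\ell)})$
from $L^1(\pi)$ to~$L^\infty$. So we can fix $\ell=O(\log(1/\delta))$,
independent of $x$, such that $\ell(1-\gamma/2)^\ell\le\delta$ and
\begin{equation}\label{mix}
 (K^\ell-N^\ell)(y,y')=\pi_{y'}(1+O(\delta)).
\end{equation}

Let $e$ join row $u$ to column~$v$. Call an $\ell$-step walk \emph{good} if
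its moves form a path of length at least~$3$, with no repeated vertex, from
the head of $e$ to its tail. Let $a(x)$ be the probability that a walk started
at the head is good. Walks with exactly one move contribute $N^\ell(v,u)$ to
$K^\ell(v,u)$, and $O(\delta\pi_v)$ to $K^\ell(u,v)$. A walk that leaves a
vertex and returns to it uses $A$ in between. So, by \eqref{smooth} and a
union bound over the two times, such walks contribute
$O(\ell^2\delta)\max_jK^j(y,y')$ to $K^\ell(y,y')$. Finally, $N^j(u,v)=0$ and
$N^j(v,u)=O(x_{uv}/d_v)$, where $x_{uv}$ is the sum of $x$ over the edges
joining $u$ and~$v$. With \eqref{smooth} and \eqref{mix} we obtain
\begin{equation}\label{good}
\begin{aligned}
 a(x)&=\pi_v(1+O(\delta')) &&\text{if }x_e=1,\\
 \pi_u-O(\delta')(\pi_u+x_{uv}/d_v)\le a(x)&\le\pi_u(1+O(\delta))
   &&\text{if }x_e=0.
\end{aligned}
\end{equation}

A good walk forms a directed cycle with~$e$. Replace $x_f$ by $1-x_f$ on this
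cycle and run the walk backwards. This is a bijection between pairs
$(x,\text{good walk})$ with $x_e=0$ and those with $x_e=1$. For an edge $f$ of
the cycle, $p_f^{x_f}(1-p_f)^{1-x_f}\abs{x_f-p_f}=p_f(1-p_f)$ is unchanged.
Each holding probability changes by $O(\delta)$, by~\eqref{flat}. Hence
\[
 p_ed_v\E_\mu[(1-x_e)a(x)]=(1+O(\ell\delta))\,(1-p_e)d_u\E_\mu[x_ea(x)].
\]
The first line and the upper bound in \eqref{good} now give
$\E_\mu x_e\le p_e(1+O(\delta'))$ for all~$e$. It follows that
$\E_\mu x_{uv}/d_v=O(\pi_u)$ and $\mu(x_e=0)\ge\gamma/2$, so the lower bound
in \eqref{good} gives the reverse inequality.
\end{proof}

Let $q\in\PP$ be admissible. As in the proof of Lemma~\ref{vertex}, the map
$p\mapsto q+p-\E_\mu x$ has a fixed point $p\in\PP$ with
$p_e=q_e(1+O(\delta'))$. The corresponding $\mu$ has mean $q$, so
$\nabla S(q)=-\logit p$. Therefore, for directions $y$ within $\PP$,
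\begin{equation}\label{lipschitz}
 y\cdot\nabla(S-h)(q)=O(\delta'\norm y_1).
\end{equation}

\subsection{Expressing the entropy as an integral}\label{s:cut}

Fix an admissible $q\in\PP$ and a vertex $o$ of degree~$\Delta$. In this
subsection and the next, we assume that $\Delta$ exceeds a large constant
depending on~$\gamma$.

Give each edge $e=uv$ two 0-1 variables $x_{e,u}$ and $x_{e,v}$. Let $\Omega$
be the set of assignments with $\sum_{e\ni v}x_{e,v}=d_v$ for every $v\ne o$.
Let $\pi_e^\tau$ be the law of a pair of 0-1 variables with means $q_e$ and
covariance~$\tau w_e$. Thus $\pi_e^\tau(0,1)=\pi_e^\tau(1,0)=(1-\tau)w_e$.
For $0\le\tau<1$ define
\[
 F(\tau)=\max_\nu\Bigl(\Ent\nu+\sum_{e=uv}\E_\nu\log\pi_e^\tau(x_{e,u},x_{e,v})\Bigr),
\]
where $\nu$ ranges over the distributions on $\Omega$ with
$\E_\nu x_{e,v}=q_e$ whenever $e\ni v$.

At $\tau=0$ the sum over edges is $-2h(q)$ for every $\nu$, and the maximiser
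is a product over the vertices. So $F(0)=\sum_vS_v(q)+I_o(q)-2h(q)$. As
$\tau\to1$ we have $\log\pi^\tau_e(0,1)\to-\infty$, so all limit points of the
maximisers are supported on assignments with $x_{e,u}=x_{e,v}$ for all~$e$.
Such assignments also satisfy the degree condition at~$o$. Hence
$F(\tau)\to S(q)-h(q)$, and
\begin{equation}\label{integral}
 S(q)-\Phi(q)=I_o(q)+\int_0^1F'(\tau)\,d\tau.
\end{equation}

By \eqref{dual}, the maximiser $\nu_\tau$ is proportional to
$\prod_e\omega_e(x_{e,u},x_{e,v})$. Here $\omega_e$ is positive, is continuous
in $\tau$, and has the same odds ratio as $\pi_e^\tau$. In particular,
\begin{equation}\label{ferro}
 \omega_e(0,0)\omega_e(1,1)\ge\omega_e(0,1)\omega_e(1,0).
\end{equation}
For a list $X$ of vertices, repetitions allowed, let $Z(X)$ be the total
weight $\prod_e\omega_e$ of the assignments whose sum at each $v\ne o$ is
$d_v$ minus the number of occurrences of $v$ in~$X$. Occurrences of $o$ have
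no effect. Define
\[
 Y(X)=\frac{Z(X)}{Z(\emptyset)}\prod_{a\in X}\frac{Z(\emptyset)}{Z(a)},\qquad
 \av{X'}_X=\frac{Y(XX')}{Y(X)},\qquad
 D_{ab}(X)=\eps_a\eps_b\bigl(\av a_X\av b_X-\av{ab}_X\bigr),
\]
the last two when $Z(X)>0$. Put
$g_{ab}=D_{ab}(\emptyset)=\eps_a\eps_b(1-Y(ab))$, and note that $g_{ao}=0$.
When an edge $e$ has been specified, a hat denotes the same quantity with $e$
and its two variables deleted. Every vertex $v$ meets more than $d_v$ edges,
so $Z(X)$ and $\hat Z(X)$ are positive if $X$ has no repetitions.

Let $\ell_e(t)$ be the logarithm of the odds ratio of $\pi_e^t$, so that
$\ell_e'(t)=w_e\sum_{x,y}1/\pi_e^t(x,y)$. Under $\nu_\tau$, the pair on
$e=uv$ has law proportional to $\omega_e(x,y)\hat Z(u^xv^y)$. This law is
$\pi_e^{\tau_e}$ for some $\tau_e$, and
$\ell_e(\tau_e)-\ell_e(\tau)=\log(1+\hat g_{uv})$. The function $\ell_e$ is a
sum of four increasing terms $\pm\log\pi_e^t(x,y)$, so none of them varies by
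more than $\abs{\log(1+\hat g_{uv})}$ between $\tau$ and~$\tau_e$. Therefore,
provided $0\le\hat g_{uv}\le1$ for every edge,
\begin{gather}
 1-\tau_e=(1-\tau)(1+O(\hat g_{uv})),\label{taue}\\
 F'(\tau)=\sum_e\E_{\nu_\tau}\frac{\partial}{\partial\tau}\log\pi_e^\tau
 =\sum_ew_e(\tau_e-\tau)\ell_e'(\tau)
 =\sum_{e=uv}w_e\bigl(\hat g_{uv}+O(\hat g_{uv}^2)\bigr).\label{derivative}
\end{gather}

Our control over $\hat g$ comes from the next lemma. It is a consequence of
the Rayleigh inequalities for stable polynomials (see
Br\"and\'en~\cite{Branden}).

\begin{lemma}\label{stable}
Let $Z(X)>0$ and $a,b,c\in V$. Omitting $X$ from the notation, put
\[
 \kappa=\av{abc}-\av{ab}\av c-\av{ac}\av b-\av{bc}\av a+2\av a\av b\av c.
\]
Then $D_{ab}\ge0$ and $\kappa^2\le4D_{ab}D_{ac}D_{bc}$. If $\av c\ge1$, then
\begin{equation}\label{shift}
 \abs{D_{ab}(Xc)-D_{ab}}\le2\sqrt{D_{ab}D_{ac}D_{bc}}+D_{ac}D_{bc}.
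\end{equation}
The same statements hold with an edge deleted.
\end{lemma}

\begin{proof}
A polynomial is \emph{stable} if it is identically zero, or has no zero with
all variables in the open upper half-plane. Stability is preserved by
differentiation and by giving a variable a real value
\cite[Lemma~2.4]{Wagner}, and hence by extracting coefficients.

Take variables $\zeta_v$ for $v\ne o$, and put $\zeta_o=1$. Consider
\[
 (1+y_1\zeta_a)(1+y_2\zeta_b)(1+y_3\zeta_c)
 \prod_{e=uv}\,\sum_{i,j\in\{0,1\}}\omega_e(i,j)\zeta_u^i\zeta_v^j.
\]
A real polynomial $\alpha+\beta y+\beta'y'+\alpha'yy'$ is stable exactly when
$\beta\beta'\ge\alpha\alpha'$, as one sees by solving for~$y'$. So, by
\eqref{ferro}, each factor is stable in the variables $\eps_v\zeta_v$,
$-\eps_ay_1$, $-\eps_by_2$, $-\eps_cy_3$. Extract the coefficient in $\zeta$
corresponding to $X$, rescale the $y_i$ by positive constants, and set
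$y_3=t\in\mathbb R$. The same criterion gives
\[
 \eps_a\eps_b\bigl((\av a+t\av{ac})(\av b+t\av{bc})
   -(1+t\av c)(\av{ab}+t\av{abc})\bigr)\ge0.
\]
After division by $(1+t\av c)^2$, with $s=t/(1+t\av c)$, this reads
\[
 D_{ab}-\eps_a\eps_b\,\kappa s+D_{ac}D_{bc}\,s^2\ge0.
\]
By continuity it holds for all real $s$, which proves the first two claims.
The value of the quadratic at $s=1/\av c$ is $D_{ab}(Xc)$, which
gives~\eqref{shift}.
\end{proof}

\subsection{Evaluating the integral}\label{s:green}

Define
\[
 T=\Delta+(1-\tau)M,\qquad \eta=\delta^{1/2}+T^{-1/2},\qquad
 b_{ua}=\begin{cases}1/d_u&\text{if }a=u,\\ 1/T&\text{if }a\ne u.\end{cases}
\]
Note that $d_u\le T\le2M$. Let $L_\tau$ be the matrix indexed by
$V\setminus\{o\}$ with diagonal entries $\sigma_u$ and off-diagonal entries
$-\tau w_{uv}$. It is positive definite by~\eqref{gap}. Put $G=L_\tau^{-1}$.

\begin{lemma}\label{green}
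If $\abs{r_u}\le\sigma_u/T$ for all $u\ne o$ and
$\abs{\sum_{u\ne o}r_u}\le1$, then $\norm{Gr}_\infty=O(1/T)$. Moreover,
$G_{ua}=\mathbf1_{u=a}/\sigma_u+O(1/T)$.
\end{lemma}

\begin{proof}
The row sums of $L_\tau$ are $\chi_u=(1-\tau)\sigma_u+\tau w_{uo}$. They
satisfy $\chi_u=O(\sigma_uT/M)$ and $\sum\chi_u\ge\gamma T/2$. Put
$k=\sum r_u/\sum\chi_u=O(1/T)$ and $f=Gr-k\mathbf1$. Then $\sum\chi_uf_u=0$
and $(L_\tau f)_u=r_u-k\chi_u=O(\sigma_u/T)$.

Write $\norm f^2=\sum_{u\ne o}\sigma_uf_u^2$. For any real $a$,
Cauchy--Schwarz gives
$\abs a=\abs{\sum\chi_u(f_u-a)}/\sum\chi_u=O(\norm{f-a}/\sqrt M)$, and so
$\norm f=O(\norm{f-a})$. Now
$f^{\mathsf T}L_\tau f=(1-\tau)\norm f^2+\tau\sum_{e=uv}w_e(f_u-f_v)^2$ with
$f_o=0$. Hence \eqref{gap} gives
$\norm f^2=O(f^{\mathsf T}L_\tau f)=O(\norm f\sqrt M/T)$. Thus
$\sum\sigma_u\abs{f_u}=O(M/T)$, and the equation at $u$ with \eqref{flat}
gives $f_u=O(1/T)$.

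For the last claim, apply this to $r_u=\tau w_{ua}/\sigma_a$, for which
$(Gr)_u=G_{ua}-\mathbf1_{u=a}/\sigma_a$.
\end{proof}

\begin{lemma}\label{correlation}
For $0\le\tau<1$ and every edge $e=uv$ not containing $o$,
\[
 \hat g_{uv}=G_{uv}-\frac{\tau w_e}{\sigma_u\sigma_v}+O(\eta/T).
\]
\end{lemma}

\begin{proof}
We use a continuity argument in~$\tau$. For a constant $B$ to be chosen,
suppose that
\begin{equation}\label{apriori}
 \hat g_{ua}\le Bb_{ua}\quad\text{for every edge $e$, each end $u$ of $e$,
 and every $a\in V$.}
\end{equation}
We write $O_B(\,)$ when the constant may also depend on~$B$.

Fix $e=uv$ and $a\in V$, and put $\beta_a=b_{ua}+b_{va}$. Let $(x,y)$ be the
pair on $e$ under $\nu_\tau$. For a list $X$ define the random variable
$R_X=\hat Y(u^xv^yX)/\hat Y(u^xv^y)$. By Lemma~\ref{stable},
\begin{equation}\label{Ra}
 R_a=1-\eps_u\eps_a(x\hat g_{ua}-y\hat g_{va})+xy\,O_B(\eta\beta_a).
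\end{equation}
Indeed, this is exact unless $x=y=1$. In that case
$R_a-1=(\kappa-\eps_u\eps_a(\hat g_{ua}-\hat g_{va}))/(1+\hat g_{uv})$, where
$\abs\kappa\le\hat g_{uv}^{1/2}(\hat g_{ua}+\hat g_{va})$. Since
$\Prob((x,y)\ne(0,0))\le2q_e$ and $q_e\beta_a=O(\delta)$, we have
$\E R_a=1+O_B(\delta)$.

\smallskip
We first compare $\hat g$ with~$g$. Summing over the values of $(x,y)$ shows
that $Y(ua)=\E R_{ua}/(\E R_u\E R_a)$, so
\begin{equation}\label{total}
 g_{ua}\E R_u\E R_a=\E\hat D_{ua}(u^xv^y)-\eps_u\eps_a\Cov(R_u,R_a).
\end{equation}
For any $c$ we have $b_{uc}b_{ca}\le b_{ua}/d_c$. Thus \eqref{shift} gives
$\hat D_{ua}(c)=\hat g_{ua}+O_B(b_{ua}d_c^{-1/2})$ for $c\in\{u,v\}$. In
particular $\hat D_{ua}(v)=O_B(b_{ua})$ and $\hat D_{uu}(v)=O_B(b_{uu})$.
Since $\hat Y(uv)\ge1$, we can apply \eqref{shift} again, with $X=(v)$ and
$c=u$, to get $\hat D_{ua}(uv)=\hat D_{ua}(v)+O_B(b_{ua}d_u^{-1/2})$. As
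$q_ed_c^{-1/2}\le(q_e/d_c)^{1/2}=O(\delta^{1/2})$ for $c\in\{u,v\}$, the first
term on the right of \eqref{total} is $\hat g_{ua}+O_B(\eta b_{ua})$.

If $a\ne v$, the covariance in \eqref{total} is
$O_B(q_e\beta_u\beta_a)=O_B(\delta b_{ua})$. For $a=v$, note that
$R_u-1+x\hat g_{uu}$ vanishes at $(0,0)$ and is otherwise
$O_B(1/T+\eta/d_u)$, and similarly for~$R_v$. By \eqref{flat} and
\eqref{taue}, the covariance is then
$\tau w_e\hat g_{uu}\hat g_{vv}+O_B(\eta/T)$. Altogether,
\begin{equation}\label{compare}
 g_{ua}=\hat g_{ua}+\mathbf1_{a=v}\,\tau w_e\hat g_{uu}\hat g_{vv}
 +O_B(\eta b_{ua}).
\end{equation}
In particular, $g_{ua}-\hat g_{ua}$ and $g_{va}-\hat g_{va}$ are
$O_B(\eta\beta_a)$.

\smallskip
Next we derive an equation for~$g$. Let $a\ne o$. Lowering the degree of $a$
by one, with the weights unchanged, multiplies the law of $(x,y)$ by
$R_a/\E R_a$. Let $J_{e,u}$ be $-\eps_u\eps_a$ times the resulting change in
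the mean of $x_{e,u}$, and define $J_{e,v}$ in the same way. By \eqref{Ra} and
\eqref{taue},
\begin{align*}
 J_{e,u}&=-\eps_u\eps_a\Cov(x,R_a)/\E R_a
   =w_e(\hat g_{ua}-\tau\hat g_{va})+O_B(\eta w_e\beta_a),\\
 J_{e,u}+J_{e,v}&=-\eps_u\eps_a\E[(x-y)R_a]/\E R_a
   =(1-\tau_e)w_e(\hat g_{ua}+\hat g_{va})/\E R_a.
\end{align*}
So the errors $r_{e,u}=w_e(g_{ua}-\tau g_{va})-J_{e,u}$ satisfy
\[
 r_{e,u}=O_B(\eta w_e\beta_a),\qquad
 r_{e,u}+r_{e,v}=O_B((1-\tau)\eta w_e\beta_a).
\]
Put $r_u=\sum_{e\ni u}r_{e,u}$. The first bound and \eqref{flat} give
$r_u=O_B(\eta)(\mathbf1_{u=a}+\sigma_u/T)$, and in particular $r_o=O_B(\eta)$.
The second gives $\sum_{u\in V}r_u=O_B(\eta)$, because $(1-\tau)M\le T$.

For $u\ne o$, the degree condition at $u$ says that
$\sum_{e\ni u}J_{e,u}=\mathbf1_{u=a}$. Since $g_{oa}=0$, this is the equation
$(L_\tau g_{\cdot a})_u=\mathbf1_{u=a}+r_u$. Treating the entry $r_a$
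separately, we conclude from Lemma~\ref{green} that
\begin{equation}\label{solved}
 g_{ua}=G_{ua}+O_B(\eta b_{ua})\qquad(u,a\ne o).
\end{equation}

\smallskip
It remains to justify \eqref{apriori}. At $\tau=0$ the weights factorise over
the vertices, so $\hat g_{ua}=0$ for $a\ne u$. For $u\ne o$, in the notation
of the proof of Lemma~\ref{vertex} with $d=d_u$,
$\hat g_{uu}=1-P^e_dP^e_{d-2}/(P^e_{d-1})^2$. This is at most $1$, and is
$O(1/d_u)$ for large $d_u$ by~\eqref{llt}. Choose $C_0=C_0(\gamma)$ so that
$\hat g_{ua}\le C_0b_{ua}$ at $\tau=0$ and $G_{ua}\le C_0b_{ua}$ for all
$\tau$. Take $B=3C_0$.

Whenever \eqref{apriori} holds, \eqref{compare} and \eqref{solved} give
$\hat g_{ua}\le(C_0+O_B(\eta))b_{ua}\le2C_0b_{ua}$, since
$\eta\le\delta^{1/2}+\Delta^{-1/2}$ is small. By continuity, \eqref{apriori}
holds for all $\tau\in[0,1)$. The same two equations give
$\hat g_{uu}=(1+O(\eta))/\sigma_u+O(1/T)$, and similarly for~$v$. The lemma is
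now the case $a=v$ of \eqref{compare} and~\eqref{solved}.
\end{proof}

Edges at $o$ have $\hat g_{uv}=0$, and
$\frac d{d\tau}\log\det L_\tau=-2\sum_{e=uv\not\ni o}w_eG_{uv}$. Also
$\int_0^1\eta M/T\,d\tau=O(\xi_0)$, where
$\xi_0=\delta^{1/2}\log(1/\delta)+\Delta^{-1/2}$. So \eqref{derivative} and
Lemma~\ref{correlation} give
\[
 \int_0^1F'(\tau)\,d\tau=-\tfrac12\log\frac{\det L_1}{\prod_{v\ne o}\sigma_v}
 -\tfrac12\sum_{e=uv\not\ni o}\frac{w_e^2}{\sigma_u\sigma_v}+O(\xi_0).
\]
Including the edges at $o$ changes the last sum by $O(\delta)$. The ratio
under the logarithm is the cofactor at $(o,o)$ of the normalised Laplacian of
the weights~$w$. That matrix has unit null vector $(\sqrt{\sigma_v/(2W)})_v$,
and its nonzero eigenvalues have product $2\prod_{i\ge2}(1-\theta_i^2)$. The
cofactor is therefore $(\sigma_o/W)\prod_{i\ge2}(1-\theta_i^2)$. Using
Lemma~\ref{vertex}(c) for $I_o$ in \eqref{integral}, we arrive at
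\begin{equation}\label{large}
 S(q)=\Phi(q)+\Lambda(q)+O\bigl(\delta^{1/2}\log(1/\delta)+\Delta^{-1/2}\bigr).
\end{equation}
This proves Theorem~\ref{entropy} when $\Delta\ge\delta^{-1/2}$.

\subsection{Merging rows of small degree}\label{s:merge}

Suppose now that $\Delta<\delta^{-1/2}$. Since $M\ge1/\delta$, there is a set
$U$ of rows whose degrees have sum $t\in[\delta^{-1/2},2\delta^{-1/2}]$. For a
column $v$ put $c_v=\sum_{u\in U}q_{uv}\le td_v/(\gamma M)$. Let $N$ be a
large integer. We form two new weighted multigraphs, in each case first
deleting the edges at~$U$ and then adding edges to the columns with $c_v>0$.
\begin{itemize}
\item For $q^1$, join each $u\in U$ to $v$ by $N$ edges of value $d_uc_v/(tN)$.
\item For $q^2$, replace $U$ by one row $o$ of degree $t$, and join $o$ to $v$
 by $N$ edges of value $c_v/N$.
\end{itemize}
Both have the prescribed sums and satisfy (A1). Condition (A2) for $q^2$ is
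(A2) for $q$ applied to functions constant on~$U$. For $q^1$, replacing $f$ on
$U$ by its $d$-weighted mean $\bar f$ reduces both sums in (A2) by
$\sum_{u\in U}d_u(f_u-\bar f)^2$, so (A2) for $q^1$ follows from (A2)
for~$q^2$. The open segment from $q$ to $q^1$, on the union of their edge
sets, is then admissible too. By \eqref{lipschitz},
\begin{equation}\label{qq1}
 (S-h)(q)=(S-h)(q^1)+O(t\delta').
\end{equation}

Put $\mathcal M=t!/\prod_{u\in U}d_u!$. We claim that
$S(q^1)-S(q^2)\to\log\mathcal M$ as $N\to\infty$. Given a random subgraph
attaining $S(q^2)$, share its $t$ edges at $o$ uniformly among the rows in
$U$, giving $d_u$ to~$u$. The result has mean $q^1$, so
$S(q^1)\ge S(q^2)+\log\mathcal M$. Conversely, take a random subgraph
attaining $S(q^1)$ and expose the edges not meeting~$U$. This determines the
number $k_v$ of edges from each column $v$ to $U$, and leaves at most
$\mathcal MN^t/\prod_vk_v!$ completions. In the merged graph there are
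$\prod_v\binom N{k_v}=(1+o(1))N^t/\prod_vk_v!$ completions, and a uniform
choice among them gives mean~$q^2$. Hence
$S(q^1)\le S(q^2)+\log\mathcal M+o(1)$, as claimed.

Directly, $h(q^1)-h(q^2)\to\sum_{u\in U}d_u\log(t/d_u)$. With \eqref{qq1} we
find, for large $N$, that
\[
 (S-h)(q)-(S-h)(q^2)=\iota(t)-\sum_{u\in U}\iota(d_u)+O(t\delta').
\]
By Lemma~\ref{vertex}(d), $I_u(q)=\iota(d_u)+O(\delta d_u)$ for $u\in U$, and
$I_o(q^2)=\iota(t)+O(\delta t)$. By Lemma~\ref{vertex}(a),
$I_v(q)-I_v(q^2)=O(\delta c_v)$ for each column~$v$. Since
$S-\Phi=S-h+\sum_vI_v$, we obtain
\[
 (S-\Phi)(q)=(S-\Phi)(q^2)+O(t\delta').
\]

Passing from $q$ to $q^2$ changes $W$, and $\sigma_v$ for each column $v$, by
a factor $1+O(t/M)$. The rows in $U$, or the row $o$, contribute to
$\Gamma^{\mathsf T}\Gamma$ a positive semidefinite matrix of trace $O(t/M)$,
and contribute $O(t/M)$ to the last sum in~$\Lambda$. So Lidskii's inequality
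gives $\Lambda(q^2)=\Lambda(q)+O(t/M)$.

Finally, $q^2$ has largest degree $t\ge\delta^{-1/2}$, and
$t/M\le2\delta^{1/2}$. Thus \eqref{large} holds for $q^2$ with error
$O(\delta^{1/4}\log(1/\delta))$, which also absorbs $t\delta'$ and $t/M$. This
completes the proof of Theorem~\ref{entropy}.\qed

\subsection{Completing the enumeration}\label{s:finish}

\begin{proof}[Proof of Theorem~\ref{main}]
We first locate a maximum of~$\Phi$. For $\gamma/2$-admissible $q\in\PP$,
Lemma~\ref{vertex}(a) shows that $\Phi$ has gradient
$-\logit q+\tilde\zeta(q)$ within $\PP$, where $\tilde\zeta$ is continuous and
$\norm{\tilde\zeta(q)}_\infty\le C\delta$ for some $C=C(\gamma)$. Apply
Lemma~\ref{perturb}(b) with $p=\lambda$ and $\eta=C\delta$, and call the
resulting vector $q(\zeta)$. The map $\zeta\mapsto\tilde\zeta(q(\zeta))$ on
$[-\eta,\eta]^E$ has a fixed point. At the corresponding $q^*\in\PP$ the
gradient of $\Phi$ is a potential, so $q^*$ is stationary. By
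Lemma~\ref{concave},
\begin{equation}\label{qstar}
 \Phi(q^*)=\Phi^*,\qquad q^*_e=\lambda_e(1+O(\delta)).
\end{equation}

Since $\logit\lambda$ is a potential, the distribution in
Lemma~\ref{switching} with $p=\lambda$ is uniform on $\B(\svec,\tvec,H)$. Its
mean $q^\circ$ therefore satisfies $q^\circ_e=\lambda_e(1+O(\delta'))$. Now
Theorem~\ref{entropy} and \eqref{Lambdacont} give
\[
 \Phi^*+\Lambda(\lambda)-O(\xi)\le S(q^*)\le\log\abs{\B(\svec,\tvec,H)}
 =S(q^\circ)\le\Phi^*+\Lambda(\lambda)+O(\xi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Part (b) is the estimate of $q^\circ$ just used. For (a), write
$q_e=\lambda_e+w_ey_e$ with $\norm y_\infty=O(\delta)$, and put
$z_e=z_{e,u}+z_{e,v}$ for $e=uv$. Then $q\in\PP$ exactly when $y$ is
orthogonal to all potentials in the inner product with weights~$w$. For such
$y$, Taylor's theorem and Lemma~\ref{vertex}(a) give
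\[
 \Phi(q)=\Phi(\lambda)+\sum_ew_e\bigl(z_ey_e-\tfrac12y_e^2\bigr)+O(M\delta^3).
\]
The sum is greatest when $y$ is the projection of $z$ orthogonal to the
potentials. This projection has entries $O(\delta)$ by Lemma~\ref{perturb}(a),
and the expansion also applies at $q^*$ by~\eqref{qstar}. Hence
\[
 \Phi^*=\Phi(\lambda)+\tfrac12\min_\phi\sum_{e=uv}w_e(z_e+\phi_u+\phi_v)^2
 +O(M\delta^3).
\]
Evaluate $\Phi(\lambda)=h(\lambda)-\sum_vI_v(\lambda)$ by
Lemma~\ref{vertex}(b), and note that $M\delta^3=\Delta^3/M^2$. The bound on
$Q$ holds because $z_{e,v}=O(\delta)$.
\end{proof}

\end{document}
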